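\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thmIntro}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\F}{\mathbb F}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\rk}{\operatorname{rk}}

\title{First-order sentences in random groups: all sentences of bounded quantifier rank at once.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, for every $q$ and every density $d<1/2$, a random group on sufficiently many generators agrees with a nonabelian free group, with overwhelming probability, on all first-order sentences of quantifier rank at most $q$ simultaneously. The estimate is uniform in the length of the relators, so it also covers the triangular and square models.
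\end{abstract}

\section{Introduction}

This paper compares random groups with free groups in first-order logic. Kharlampovich and Sklinos showed that, at density $d<1/16$, the two agree with overwhelming probability on any given universal sentence \cite{KhS1} and on any given $\forall\exists$-sentence \cite{KhS2}. Massalha reached $d<1/2$ for universal sentences and for sentences of minimal rank \cite{Ma1,Ma2}. Kharlampovich, Miasnikov and Sklinos \cite{KMS} then treated an arbitrary sentence at $d<1/2$. In all these results the sentence and the number of generators are fixed before the relator length tends to infinity.

Let $\F_n$ be the free group on $a_1,\ldots,a_n$. Our main result is

\begin{thmIntro}\label{Main}
Let $0\le d<1/2$ and $q\ge1$. There is $n_0$ such that, for all $n\ge n_0$ and all $\ell\ge3$, a random group $\Gamma$ on $n$ generators, of density $d$ at length $\ell$, has the following property with probability at least $1-n^{-(1-2d)\ell/8}$.

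Every first-order sentence of quantifier rank at most $q$, with constants from $\langle a_1,\ldots,a_q\rangle$, is true in $\Gamma$ if and only if it is true in $\F_n$.
\end{thmIntro}

The sentence may be arbitrarily long, and it may be chosen after the presentation has been drawn. One may also fix $\ell$ and let $n\to\infty$, as in the triangular and square models. The hypothesis on $n$ cannot be dropped, since the conclusion is false for $2\le n\le q$ and $d>0$ (Proposition \ref{Sharp}). We do not determine the best $n_0$, and our method gives nothing for $n<n_0$. Using \cite{KMS} in that range, we obtain a zero-one law that is uniform in both $n$ and $\ell$ (Corollary \ref{Uniform}).

The proof of Theorem \ref{Main} uses no Makanin--Razborov diagrams, formal solutions or quantifier elimination. It rests on two deterministic results. Call a group {\em $N$-tame} if its $N$-generated subgroups are free and satisfy the ascending chain condition, and the group itself is not $N$-generated.

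\begin{thmIntro}\label{Tame}
For every $q$ there is $N$ such that any two $N$-tame groups satisfy the same sentences of quantifier rank at most $q$.
\end{thmIntro}

\begin{thmIntro}\label{Bounded}
There is a function $f$ such that, for every subgroup $P$ of a free group, any family of algebraic extensions of $P$ of rank at most $k$ generates a subgroup of rank at most $f(k)$.
\end{thmIntro}

Theorem \ref{Bounded} plays the part of Sela's uniform bound on rigid and strictly solid solutions \cite{Se3}, which suggested it; see also \cite{BF}, and \cite{LW} for rank two. Lemma \ref{Generic} is a variant of Merzlyakov's argument \cite{Mer}. Freeness of subgroups of small rank in random groups goes back to Arzhantseva and Ol'shanskii \cite{AO}. It was known at small densities \cite{KS}, and for subgroups with short generators up to a sharp threshold \cite{Tsai}. In Section \ref{Random} we borrow the graph move of \cite{AO}, Ollivier's count with multiplicities \cite{Oll04}, and the separation of short and long generators in \cite{KW}. The potential used there is modelled on Hrushovski's predimension \cite{Hru} and the perimeter of McCammond and Wise \cite{MW}.

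\section{Preliminaries}

\subsection{The density model}

\begin{definition}
A random group on $n$ generators, of density $d$ at length $\ell$, is $\Gamma=\langle a_1,\ldots,a_n\mid R\rangle$, where $R$ is a list of $\lfloor(2n-1)^{d\ell}\rfloor$ independent, uniformly chosen reduced words of length $\ell$.
\end{definition}

Our proof of Theorem \ref{Main} applies equally to shorter lists and to cyclically reduced words. The latter, with $\ell=3$ and $\ell=4$, give the triangular and square models.

We write $|\alpha|$ for the length of a word or path, and $\|\alpha\|$ for the word length of the element of $\Gamma$ that it represents. We write $|D|$ for the number of faces of a van Kampen diagram. We will need two local-to-global principles due to Gromov.

\begin{fact}[{\cite[Theorem 60, Proposition 15]{Oll05}}; see also {\cite[Section 2]{Tsai}}]\label{Iso}
For every $\eta>0$ there are $K_0$ and $\delta$ with the following property. Suppose all relators of a finite presentation have length $\ell$, and $|\partial D|\ge2\eta\ell|D|$ for every reduced diagram with at most $K_0$ faces. Then every trivial word $w$ bounds a reduced diagram with at most $|w|/(\eta\ell)$ faces, and the Cayley graph is $\delta\ell$-hyperbolic.
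\end{fact}

\begin{fact}[{\cite[Chapter 3]{CDP}}, rescaled by $\ell$]\label{Quasi}
For all $\delta,\lambda$ there are $A,\lambda'$ with the following property. If all subpaths $\alpha$ of length at most $A\ell$ of a path in a $\delta\ell$-hyperbolic Cayley graph satisfy $|\alpha|\le\lambda(\|\alpha\|+\ell)$, then all its subpaths satisfy $|\alpha|\le\lambda'(\|\alpha\|+\ell)$.
\end{fact}

\subsection{Subgroups of free groups}

We use Stallings graphs as in \cite{KMy}. Graphs are labelled by a basis of a free group $F$, and morphisms preserve labels. The rank of a graph is its first Betti number, and $E(\Delta)$ is its number of edges. Folding is $\pi_1$-surjective. In a folded graph, two equally labelled paths that are at the same vertex at some time coincide.

An {\em arc} is a path without repeated edges whose interior vertices have degree two. A graph is {\em made of $h$ arcs} if it is the union of $h$ arcs with disjoint interiors. For a finitely generated $1\ne H\le F$, let $T_H$ be its minimal subtree in the Cayley tree, and let $C_H=H\backslash T_H$ be its core graph. Both $C_H$ and the based Stallings graph of $H$ are made of at most $3\rk H$ arcs.

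An extension $P\le L$ of free groups is {\em algebraic} if $P$ lies in no proper free factor of $L$. The following are consequences of Kurosh's theorem \cite{MVW}; all groups mentioned are assumed free.
\begin{itemize}
\item If $L$ is algebraic over $P$, then every free factor of an overgroup of $L$ that contains $P$ contains $L$.
\item Being algebraic is transitive, and algebraic extensions of $P$ generate an algebraic extension of $P$.
\item If $L$ is algebraic over $P$ and $P\le B$, then $\langle B,L\rangle$ is algebraic over $B$.
\item If $P\le M$ and $M$ is finitely generated, then exactly one free factor of $M$ is algebraic over $P$. It is the {\em algebraic closure} of $P$ in $M$.
\end{itemize}
Ascending chains of subgroups of bounded rank in a free group stabilize (Takahasi, Higman). Hence $\F_n$ is $N$-tame for $n>N$.

\begin{lemma}\label{Standard}
Let $F$ be a free group.
\begin{enumerate}
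\item A subgroup of rank at most $r$ lies in a malnormal subgroup of rank at most $r$. Malnormal subgroups are closed under taking roots of nontrivial elements.
\item Let $B\neq1$ and $L_1,\ldots,L_h$ be finitely generated subgroups. If all $B\cap gL_ig^{-1}$ have infinite index in $B$, then some nontrivial element of $B$ is conjugate into no $L_i$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Take a maximal overgroup $Q$ of rank at most $r$. If $Q\cap gQg^{-1}\ne1$, then $Q*\mathbb Z\to\langle Q,g\rangle$ is not injective. By the Hopf property $\rk\langle Q,g\rangle\le r$, so $g\in Q$. A root of an element commutes with it, which gives the second assertion.

(2) By the fibre product construction, the subgroups $B\cap gL_ig^{-1}$ are finitely generated and form finitely many conjugacy classes in $B$. By M.~Hall's theorem, some normal subgroup $B'$ of finite index in $B$ meets each of them in a proper free factor of $B'$. These factors give finitely many proper direct summands of $H_1(B';\mathbb Z)$. Take an element whose class is nonzero and outside their union.
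\end{proof}

\subsection{Periods of words}

A {\em repetition} at a factorization $w=w'w''$ is a nonempty word $z$ such that one of $z,w'$ is a suffix of the other, and one of $z,w''$ is a prefix of the other. We use two results from \cite[Chapters 5 and 8]{Lot}.

\begin{fact}\label{Words}
(1) (Critical factorization.) A word of length at least $2$ and least period $p$ has a factorization into nonempty words at which there is no repetition shorter than $p$.

(2) A word that is not a proper power has a cyclic permutation of which no nonempty proper prefix is a suffix.
\end{fact}

\section{Algebraic extensions of bounded rank}

In this section we prove Theorem \ref{Bounded}. We first show that boundedly many identifications suffice to merge all long, equally labelled paths in a graph. A set of pairs of vertices of $\Delta$ {\em merges} two paths if every morphism from $\Delta$ to a folded graph that identifies these pairs identifies the two paths.

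\begin{lemma}\label{OneWord}
Let $w$ be a nonempty reduced word, and let $\Delta$ be a folded graph made of $h$ arcs of length at most $|w|$. Some set of at most $40h$ pairs of vertices merges all paths labelled $w$.
\end{lemma}
\begin{proof}
If $|w|<20$, identify all vertices. Otherwise subdivide $\Delta$ into at most $20h$ arcs of length at most $t=|w|/10$.

There is a factorization $w=w'w''$, and a possibly empty prefix $u$ of $w''$, such that every repetition of length at most $t$ is a power of $u$. Indeed, let $p$ be the least period of $w$. If $p>t$, use Fact \ref{Words}(1). If $p\le t$, use Fact \ref{Words}(2) to choose $|w'|,|w''|\ge t$ so that the prefix $u$ of $w''$ of length $p$ has no nonempty proper prefix that is a suffix. A repetition of length at most $t$ is then $u^ju'$, where $u'$ is both a proper prefix and a suffix of $u$. So $u'$ is empty.

The {\em centre} of a path labelled $w$ is the vertex where $w'$ ends. Assign to the path the oriented arc containing its next edge. Suppose two different paths are assigned the same oriented arc. They are reduced, so the segment of the arc between their centres is labelled by a repetition, hence by a power of $u$.

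Choose one path for each oriented arc that occurs. Identify all the chosen centres with one of them, $v$, and identify $v$ with the end of the path labelled $u$ from $v$. In a folded quotient all centres now coincide, and so do the paths.
\end{proof}

\begin{lemma}\label{AllWords}
For all $h,\kappa$ there is $c$ with the following property. If a folded graph $\Delta$ is made of at most $h$ arcs and $E(\Delta)\le\kappa s$, then some set of at most $c$ pairs of vertices merges any two equally labelled reduced paths of length at least $s$.
\end{lemma}
\begin{proof}
Put $b=\lfloor s/(2h+6)\rfloor$. If $b=0$, the number of vertices is bounded and we identify them all. Otherwise cut each arc into {\em blocks} of length $b$ and at most one shorter block. The number of blocks is bounded in terms of $h,\kappa$, and they have at most $h+1$ different lengths. For each oriented block, with label $w$, apply Lemma \ref{OneWord} to the union $\Delta_w$ of the blocks of length at most $|w|$. Take all the resulting pairs.

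Let $\alpha,\beta$ be equally labelled reduced paths of length at least $s$. Consider the time interval in which $\alpha$ crosses the block containing a middle edge of $\alpha$. If $\beta$ uses an edge of a longer block during this interval, pass to the interval in which $\beta$ crosses that block, and exchange the roles of the paths. There are at most $h$ exchanges. All intervals therefore stay within $(h+1)b\le s/2-2b$ of the middle edge and never reach the ends of the paths. In the last interval one path crosses a block, labelled $w$ say, while the other stays in $\Delta_w$. These two subpaths are merged, hence so are $\alpha$ and $\beta$.
\end{proof}

A {\em free splitting} is an action on a simplicial tree without inversions, with trivial edge stabilizers and with no global fixed point. The induction below requires a notion more flexible than algebraic extension.

\begin{definition}
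A nontrivial finitely generated $L\le F$ is {\em anchored} on $P\le F$ if $L$ has no free splitting in which all the subgroups $L_g=L\cap gPg^{-1}$, $g\in F$, are elliptic.
\end{definition}

A subgroup anchored on $P$ is anchored on every overgroup of $P$.

\begin{proposition}\label{Anchored}
For all $r,k$ there is $\rho(r,k)$ with the following property. Every $P\le F$ of rank at most $r$ lies in a malnormal subgroup $Q$ of rank at most $\rho(r,k)$ such that every subgroup of rank at most $k$ anchored on $P$ is conjugate into $Q$.
\end{proposition}
\begin{proof}
We may assume $P\ne1$, and we induct on $k$. An anchored cyclic group meets a conjugate of $P$ nontrivially, so Lemma \ref{Standard}(1) settles $k=1$.

Let $k\ge2$, and let $L$ range over the subgroups of rank $k$ anchored on $P$. Let $\Omega_L$ be the disjoint union of the core graphs of the nontrivial $L_g$. It immerses in $C_L$, and in $C_P$ after translation by $g^{-1}$. The map to $C_L$ is onto, since a missed edge would define a free splitting in which all $L_g$ are elliptic. The image $\Delta_L$ in $C_P$ is a union of maximal arcs, so it takes at most $2^{3r}$ values.

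\medskip\noindent{\bf Step 1.} {\em There is $P'\ge P$, of rank bounded in terms of $r,k$, such that each $C_L$ has an edge whose preimages in $\Omega_L$ all have the same image in $C_{P'}$.}

Fix a value $\Delta$. Among the $L$ with $\Delta_L=\Delta$ choose one, $M$, that minimizes $m=E(C_M)$. At most $3r$ components of $\Omega_M$ suffice to cover $\Delta$. Pick a vertex in each of them, identify its images in $C_P$ and $C_M$, and fold. We get a connected graph of rank at most $4r+k$, in which the image $\Delta'$ of $\Delta$ lies in the image of $C_M$. Thus $E(\Delta')\le m$. Since $\Delta'$ has no leaves, it is made of at most $3(4r+k)$ arcs.

Apply Lemma \ref{AllWords} to $\Delta'$ with $s=m/(3k)$, identify the pairs, and fold. The result defines an overgroup $P_\Delta$ of $P$ of bounded rank.

If $\Delta_L=\Delta$, a longest maximal arc of $C_L$ has length at least $s$, by the choice of $M$. As $\Omega_L$ has no leaves, every preimage of an edge of this arc extends to a lift of the whole arc. These lifts give equally labelled reduced paths in $\Delta'$, so they have the same image in $C_{P_\Delta}$. Let $P'$ be generated by all the $P_\Delta$.

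\medskip\noindent{\bf Step 2.} Let $Q$ be given by the induction hypothesis for $P'$ and $k-1$. It remains to show that each $L$ is conjugate into $Q$.

Lift the edge from Step 1 to an edge $e$ of $T_L$. After conjugating $L$, we may assume $e\subset T_{L\cap P}$. Since $F$ acts freely on edges, Step 1 gives
\begin{equation}\label{Coset}
x\in L,\quad xe\subset T_{L_g}\quad\Longrightarrow\quad x\in gP'.
\end{equation}
Collapse the edges of $T_L$ outside $Le$ to obtain a free splitting $S$ with one orbit of edges. Let $v,v'$ be the ends of $e$ in $S$, with stabilizers $A,A'$. These are nontrivial and have rank less than $k$.

Put $H=L\cap P'$. Let $S'$ be the component of $He$ containing $e$, and let $H_0$ be its stabilizer in $H$. Suppose $L_g$ is not elliptic in $S$. After conjugating it in $L$ we have $e\subset T_{L_g}$. Then (\ref{Coset}) shows that $g\in P'$ and that the image of $T_{L_g}$ lies in $S'$. So $L_g\le H_0$. Hence {\em each $L_g$ is conjugate in $L$ into $A$, $A'$ or $H_0$.}

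The group $H_0$ acts on $S'$ with one orbit of edges, so there are two cases.
\begin{itemize}
\item[(a)] Some $t\in H$ takes $v$ to $v'$. Then $L=A*\langle t\rangle$ and $H_0=\langle A\cap H,t\rangle$.
\item[(b)] No such $t$ exists. Then $H_0=\langle A\cap H,A'\cap H\rangle$.
\end{itemize}
In both cases $A\cap H$ and $A'\cap H$ are nontrivial. In case (a) they are conjugate, and if they were trivial, all $L_g$ would be conjugate into the factors of $A*\langle t\rangle$. In case (b) their orders are the degrees of $v,v'$ in $S'$. Neither degree is one, because some $L_g$ is not elliptic and so $S'$ contains a line.

We claim that $A$ is anchored on $P'$. Otherwise take a free splitting of $A$ in which all $A\cap gP'g^{-1}$ are elliptic, and equivariantly replace the vertices in $Lv$ by copies of its tree. Edge stabilizers are trivial, so we may choose freely where to reattach the two ends of $e$. Attach the first end at a vertex $y$ fixed by $A\cap H$. Attach the second at $ty$ in case (a), and at a vertex fixed by $A'\cap H$ in case (b). Now collapse the translates of $e$. We obtain a free splitting of $L$ in which $H_0$ is elliptic, as is every $L_g$ conjugate into $A$ or $A'$. This contradicts that $L$ is anchored. The same argument applies to $A'$.

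Thus $A$ and $A'$ are conjugate into $Q$. Both meet $Q$ nontrivially, so both lie in $Q$ by malnormality. Finally, $L$ is generated by $A$, $A'$ and possibly one element conjugating $A$ to $A'$. That element also lies in $Q$ by malnormality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Bounded}]
We may assume that $P\ne1$ and that the family is nonempty. Take as ambient free group $F$ the subgroup generated by the family, and fix a member $M$. Every member $L$ is algebraic over $L\cap M$, hence anchored on $M$. Let $Q\ge M$ be given by Proposition \ref{Anchored}. Each $L$ is conjugate into $Q$ and meets it nontrivially, so $L\le Q$. Thus $F=Q$, and $f(k)=\rho(k,k)$ works.
\end{proof}

\section{Validation of a sentence in a tame group}

Let $G$ be $N$-tame, let $P\le G$ have rank at most $k$, and suppose $N\ge f(k)+k$. Finitely many algebraic extensions of $P$ of rank at most $k$ generate a subgroup of rank at most $f(k)$. Indeed, adding them one at a time, each new subgroup is $N$-generated, hence free, and Theorem \ref{Bounded} applies inside it. By the chain condition the same bound holds for all of them together.

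\begin{definition}
The {\em $k$-closure} $\cl_k(P)$ is the subgroup generated by the algebraic extensions of $P$ in $G$ of rank at most $k$. It is free of rank at most $f(k)$.

For tuples $\bar x$ in $G$ and $\bar x'$ in $G'$, of length at most $k$, we write $\bar x\sim_k\bar x'$ if some isomorphism $\cl_k\langle\bar x\rangle\to\cl_k\langle\bar x'\rangle$ takes $\bar x$ to $\bar x'$.
\end{definition}

We will show that the relations $\sim_k$ form a back-and-forth system. For this we need elements that behave like new free generators.

\begin{lemma}\label{Generic}
Let $G$ be $N$-tame, with $N$ large in terms of $m\geq1$, and let $A\le G$ have rank at most $m$. There is $u\ne1$ such that every subgroup $M\ge\langle A,u\rangle$ of rank at most $m$ splits as $M_0*\langle u\rangle$ with $A\le M_0$.
\end{lemma}
\begin{proof}
Take a maximal $m$-generated subgroup containing $A$ and adjoin one element outside it. The resulting group $B$ has rank $m+1$ and lies in no subgroup of rank at most $m$. Put $Q=\cl_{2m+1}(B)$ and fix a basis of $Q$. Lengths, conjugacy and graphs below refer to $Q$.

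By Lemma \ref{Standard}(1), every subgroup of $Q$ of rank at most $m$ meets $B$ in infinite index. So Lemma \ref{Standard}(2) lets us choose nontrivial $b_1,\ldots,b_{3m+1}\in B$ successively, such that $b_i$ is conjugate into no subgroup of rank at most $m$ whose core graph has at most $|b_1|+\cdots+|b_{i-1}|$ edges. They have two properties.
\begin{itemize}
\item[(i)] Distinct $b_i$ have no conjugate nontrivial powers. This holds because the maximal cyclic subgroups containing earlier elements were excluded.
\item[(ii)] No $L\le Q$ of rank at most $m$ contains conjugates of nontrivial powers of all the $b_i$.
\end{itemize}
For (ii) we may assume $L$ malnormal. Then the cyclic reduction of each $b_i$ labels a loop in $C_L$. By the choice of $b_i$, this loop is not contained in the union of the earlier ones. But each loop covers a union of maximal arcs, and there are at most $3m$ of these.

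Put $u=b_1^p\cdots b_{3m+1}^p$ with $p$ large. By (i), its reduced form consists of powers $\beta_i^{p_i}$ separated by words of bounded length. Here $\beta_i$ is a fixed cyclically reduced conjugate of the maximal root of $b_i$, and $p_i\to\infty$ with $p$.

Given $M$, let $L$ be the algebraic closure of $\langle A,u\rangle$ in $M$. Then $\langle B,L\rangle$ is algebraic over $B$ and has rank at most $2m+1$. So $L\le Q$. Let $\Theta$ be the based Stallings graph of $L$. It is made of at most $3m$ arcs, with the base vertex interior to none.

By (ii), there is $i$ such that no nontrivial power of $\beta_i$ labels a closed path in $\Theta$. The subpath $\beta_i^{p_i}$ of the loop $u$ therefore visits at least $p_i$ vertices. Hence it contains a segment $I$ of an arc whose length tends to infinity with $p$, uniformly in $L$.

A reduced loop at the base vertex that uses an edge of $I$ crosses all of $I$. For large $p$, the loops of a fixed generating set of $A$ are too short to do so. Consider a crossing of $I$ by $u$. By (i), and since $\beta_i$ is not conjugate to its inverse, all but a bounded part of it lies in $\beta_i^{p_i}$, and it runs in the same direction as the first crossing. Since $\beta_i$ is not a proper power, two crossings would pass the middle of $I$ at positions congruent modulo $|\beta_i|$. This would give a closed path labelled by a power of $\beta_i$.

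So the middle edge of $I$ is crossed exactly once by $u$ and is not used by $A$. Deleting it gives $L=L_0*\langle u\rangle$ with $A\le L_0$. As $L$ is a free factor of $M$, the lemma follows.
\end{proof}

\begin{lemma}\label{Forth}
For every $k$ there are $k^+\ge k$ and $N$ with the following property. Let $G,G'$ be $N$-tame, and let $\bar x\sim_{k^+}\bar x'$ be tuples of length less than $k$. Then for every $y\in G$ there is $y'\in G'$ with $\bar xy\sim_k\bar x'y'$.
\end{lemma}
\begin{proof}
Put $r=f(k)$, let $k_t=k+(r-t)(k+2r)$ for $0\le t\le r$, and let $k^+=k_0+k+r$. Take $N$ large in terms of $k^+$. Write $P=\langle\bar x\rangle$, $P'=\langle\bar x'\rangle$ and $J=\cl_k\langle\bar x,y\rangle$. The given isomorphism $\phi$ matches the algebraic extensions of $P$ of rank at most $k^+$ with those of $P'$.

Choose $t$ minimal such that $J\le\langle A,u_1,\ldots,u_t\rangle$ for some $u_i\in G$ and some algebraic extension $A$ of $P$ of rank at most $k_t$. The value $t=r$ is allowed, with $A=P$. Put $m=k_t+t+k\le k^+$. We claim:
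\begin{equation}\label{Free}
\text{if $B\ge A$ is algebraic over $P$ and $\rk B\le m$, then }\langle B,\bar u\rangle=B*F(\bar u),
\end{equation}
where $F(\bar u)$ is free with basis $\bar u$.

We may assume $t\ge1$, and we may replace $B$ by an algebraic extension of $B$ of least rank. Write $\langle B,\bar u\rangle=B^+*U$, where $B^+$ is the algebraic closure of $B$. Then $\rk B\le\rk B^+\le m+t\le k_{t-1}$. Minimality of $t$ forces $\rk U\ge t$. Hence $\langle B,\bar u\rangle$ has rank at least $\rk B+t$, and the Hopf property gives (\ref{Free}).

Let $A'=\phi(A)$. Applying Lemma \ref{Generic} successively $t$ times, we find $\bar u'$ in $G'$ such that every subgroup of rank at most $m$ containing $A'$ and $\bar u'$ splits as $M_0*F(\bar u')$ with $A'\le M_0$. In particular, $\phi|_A$ and $\bar u\mapsto\bar u'$ define an isomorphism
$$\psi:A*F(\bar u)\longrightarrow A'*F(\bar u').$$
Put $y'=\psi(y)$. Since $\psi$ is injective, $\psi(J)\le\cl_k\langle\bar x',y'\rangle$.

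Conversely, let $L'$ be algebraic over $\langle\bar x',y'\rangle$ and of rank at most $k$. The group $\langle A',\bar u',L'\rangle$ has rank at most $m$, so it splits as $M_0*F(\bar u')$. Let $B'$ be the algebraic closure of $A'$ in $M_0$. The free factor $B'*F(\bar u')$ contains $\bar x'$ and $y'$, so it contains $L'$.

Now $B'$ is algebraic over $P'$ and has rank at most $m$. So (\ref{Free}) applies to $B=\phi^{-1}(B')$, and $\psi$ extends to an isomorphism $B*F(\bar u)\to B'*F(\bar u')$. The preimage of $L'$ is algebraic over $\langle\bar x,y\rangle$ and has rank at most $k$, so it lies in $J$. Therefore $\psi(J)=\cl_k\langle\bar x',y'\rangle$.
\end{proof}

\begin{corollary}\label{Types}
For every $q$ there are $k$ and $N\ge k$ with the following property. If $\bar x\sim_k\bar x'$ are tuples of length at most $q$ in $N$-tame groups, then they satisfy the same formulas of quantifier rank at most $q$.
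\end{corollary}
\begin{proof}
Tuples related by $\sim_{2q}$ satisfy the same quantifier-free formulas. Start from $2q$ and iterate $k\mapsto k^+$ a total of $q$ times. Lemma \ref{Forth}, used in both directions, handles one quantifier at each step.
\end{proof}

The $k$-closure of the trivial group is trivial. Taking empty tuples therefore proves Theorem \ref{Tame}.

\section{Tameness of random groups}\label{Random}

Fix $d<1/2$ and put $\eta=(1-2d)/8$.

\begin{definition}
A {\em folded complex} $Y$ is a finite folded graph together with a set of faces. A face is a $2$-cell attached along a closed path that reads a relator $r\in R$ from a vertex $v$, and there is at most one face for each pair $(v,r)$. We write $|Y|$ for the number of faces. The {\em complexity} of $Y$ is the maximum of $|Y|$ and the rank of its $1$-skeleton.
\end{definition}

Each face has $\ell$ {\em sides}. The {\em type} of a side is its relator, as an entry of the list $R$, together with its position. In a folded complex, as in a reduced diagram, sides on the same edge have different types. Any labelled complex can be folded without increasing its complexity: fold its $1$-skeleton and identify duplicate faces.

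Given $K\le n$, call an edge {\em special} if its label is one of $a_1^{\pm1},\ldots,a_K^{\pm1}$. Let $E^*(Y)$ count the other edges. The only probabilistic input is the following.

\begin{lemma}\label{Count}
For every $K$ and all $n$ large in terms of $K$ and $d$, with probability at least $1-n^{-\eta\ell}$ every folded complex of complexity at most $K$ satisfies
\begin{equation}\label{Sparse}
E^*(Y)\ge(1/2+2\eta)\,\ell\,|Y|.
\end{equation}
\end{lemma}
\begin{proof}
We may assume that $Y$ is the union of its faces. Its {\em shape} consists of the unlabelled graph, the boundary paths, the set of special edges, and the partition of the faces by relator. The graph has at most $K\ell$ edges, and its rank and number of components are at most $K$. It has at most $K$ leaves, since a leaf must be the starting vertex of a face. So it is made of $O(K)$ arcs and has degrees $O(K)$. The number of shapes is therefore at most $c^\ell$, with $c=c(K)$.

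Fix a shape violating (\ref{Sparse}). Number its relators so that their multiplicities satisfy $m_1\ge m_2\ge\cdots$, and order types lexicographically. Call a type {\em forced} if some side of that type lies on a special edge, or shares its edge with a side of an earlier type. Let $\kappa_i$ be the number of forced types of the $i$-th relator. Every side has a forced type, except possibly the earliest side on each non-special edge. So
$$\sum m_i\kappa_i\ge\ell|Y|-E^*(Y)>(d+2\eta)\,\ell\sum m_i.$$
By summation by parts, $\kappa_1+\cdots+\kappa_h>h(d+2\eta)\ell$ for some $h\ge1$.

Choose $h$ distinct entries of $R$ and reveal their letters in order. At a forced type the letter is restricted to at most $2K$ values, which has conditional probability at most $2K/(2n-1)$. The shape thus occurs with probability at most
$$(2n-1)^{hd\ell}\,(2K)^{K\ell}\,(2n-1)^{-h(d+2\eta)\ell}\le(2K)^{K\ell}(2n-1)^{-2\eta\ell}.$$
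Sum over shapes and take $n$ large. Conditioning on cyclically reduced relators costs only a factor $2^K$.
\end{proof}

From now on assume (\ref{Sparse}) for all folded complexes of complexity at most $K$. The constant $K$ will be chosen last, in terms of $N$ and $\eta$. For such complexes put
$$\Phi(Y)=E(Y)-(1/2+\eta)\,\ell\,|Y|.$$
Then $\Phi(Y)\ge\eta E(Y)$ and $\Phi(Y)\ge\eta\ell|Y|$. Call a subcomplex $Z$ {\em strong} in $Y$ if $\Phi(Z')\ge\Phi(Z)$ whenever $Z\subset Z'\subset Y$. The empty subcomplex is strong. We will use two observations repeatedly.

\medskip\noindent{\bf Collapsing.} Let $Z$ be strong in a connected $Y$. Any $j\geq1$ faces outside $Z$ use more than $j\ell/2$ edges outside $Z$, so one of these edges carries exactly one of their sides. Hence $Y$ collapses onto the union of $Z$ and a graph. So $\pi_1Y$ is the free product of the fundamental groups of the components of $Z$ and a free group.

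In particular $\pi_1Y$ is free, of rank $\rk Y^{(1)}-|Y|$. By (\ref{Sparse}), the same argument collapses $Y$ onto a graph without removing any special edge.

\medskip\noindent{\bf Multiplicities.} Let $W\to Y$ be a morphism from a folded complex or a reduced diagram, and let $Z\subset Y$ be a subcomplex. Let $Z_j$ be the union of $Z$ with all edges and faces having at least $j$ preimages. Sides on the same edge of $W$ have different types, so each edge of a face has at least as many preimages as the face. Hence $Z_j$ is a subcomplex. If $E'$ edges and $F'$ faces of $W$ are mapped outside $Z$, then
\begin{equation}\label{Levels}
\sum_{j\ge1}\bigl(\Phi(Z_j)-\Phi(Z)\bigr)=E'-(1/2+\eta)\,\ell F'.
\end{equation}

Apply this with $Z=\emptyset$ to the folding of a reduced diagram $D$ with $|D|\le K$. Since $2E(D)=\ell|D|+|\partial D|$, we get $|\partial D|\ge2\eta\ell|D|$. We take $K\ge K_0$, so the conclusions of Fact \ref{Iso} hold for $\Gamma$.

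An {\em expansion} of a connected labelled graph or complex $\Theta$ is a connected folded complex of complexity at most $K$ with a $\pi_1$-surjective morphism from $\Theta$. A {\em hull} of $\Theta$ is an expansion minimizing $\Phi$. A path is {\em taut} if it is shortest in its homotopy class relative to its ends.

\begin{lemma}\label{Hull}
Let $Y_0$ be a hull of a connected graph $\Theta$ of rank at most $N$ with at most $C\ell$ edges. Suppose $K\ge N+(C+2A)/\eta$.
\begin{enumerate}
\item $\Phi(Y_0)\le C\ell$ and $E(Y_0)\le C\ell/\eta$, and $Y_0$ has complexity at most $N+C/\eta$.
\item $Y_0$ embeds as a strong subcomplex in each of its expansions $Y$. In particular $\pi_1Y_0\to\pi_1Y$ is an isomorphism.
\item Every taut path $\alpha$ in $Y_0$ of length at most $A\ell$ satisfies $|\alpha|\le\lambda_0\|\alpha\|$, where $\lambda_0=1+1/(2\eta)$.
\end{enumerate}
\end{lemma}
\begin{proof}
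(1) Compare $Y_0$ with the folding of $\Theta$, and use $\rk Y_0^{(1)}-|Y_0|=\rk\pi_1Y_0\le N$.

(2) Let $Y_0'$ be the image of $Y_0$, and let $Z\supset Y_0'$ minimize $\Phi$ among such subcomplexes. We may take $Z$ connected. It is strong, so $\pi_1Z\to\pi_1Y$ is injective. Hence $Z$ is an expansion of $Y_0$, and
$$\Phi(Y_0)\le\Phi(Z)\le\Phi(Y_0').$$
On the other hand, (\ref{Levels}) for the empty subcomplex gives $\Phi(Y_0)\ge\Phi(Y_0')$, strictly if some edge has two preimages. So equality holds throughout, the map is injective on edges and faces, and we may take $Z=Y_0'$. No vertices are identified either, since $\pi_1Y_0\to\pi_1Y_0'$ is onto.

(3) Let $\gamma$ be a geodesic word for $\alpha$. Let $D$ be a reduced diagram for $\alpha\gamma^{-1}$ with at most $2A/\eta$ faces. Wedge $D$ to $Y_0$ at the start of $\alpha$ and fold. We obtain an expansion $Y$, and the copy of $\alpha$ in $D$ is mapped onto $\alpha$.

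Apply (\ref{Levels}) to $D\to Y$ with $Z=Y_0$. By (2), $E'\ge(1/2+\eta)\ell F'$. An edge mapped outside $Y_0$ is bordered only by $\gamma$ and by faces mapped outside $Y_0$. So $2E'\le\ell F'+|\gamma|$, and therefore $\ell F'\le|\gamma|/(2\eta)$.

Consider the mod $2$ chain in $D$ obtained by adding to $\alpha$ the boundaries of the faces mapped into $Y_0$. It is mapped into $Y_0$. It also equals $\gamma$ plus the boundaries of the other faces, so it has at most $|\gamma|+\ell F'\le\lambda_0|\gamma|$ edges. It contains a path joining the ends of $\alpha$. The image of this path is homotopic to $\alpha$ in $Y$, hence in $Y_0$ by (2). As $\alpha$ is taut, $|\alpha|\le\lambda_0|\gamma|$.
\end{proof}

\begin{proposition}\label{RandomTame}
If $K$ is large in terms of $N$ and $\eta$, then $\Gamma$ is $N$-tame. Moreover, if $j\le N+1$ and an $N$-generated subgroup $H$ contains $a_1,\ldots,a_j$, then these are $j$ distinct members of a basis of $H$.
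\end{proposition}
\begin{proof}
Let $H\le\Gamma$ be $N$-generated. Among the connected based graphs of rank at most $N$ whose loops represent exactly $H$, choose $\Delta$ with the fewest edges. It is made of at most $3N$ arcs, with the base vertex interior to none.

Suppose $u$ is a segment of an arc, and $p$ is a path that starts at the end of $u$ and avoids its interior. Then
\begin{equation}\label{Move}
|u|\le\|up\|.
\end{equation}
Indeed, we may delete the interior of $u$ and join the ends of $up$ by a geodesic word. This preserves $H$ and does not increase the rank.

For each $C\ge1$ we will define below a number $A(C)\ge C$, depending only on $C,N,\eta$. Put $C_0=1$ and $C_{i+1}=3A(C_i)$. For some $i\le3N$, no arc has length in $(C_i\ell,C_{i+1}\ell]$. Fix $C=C_i$ and $A=A(C)$, and call an arc {\em long} if its length exceeds $3A\ell$.

Removing the interiors of the long arcs leaves components $\Delta_v$, each with at most $3NC\ell$ edges. Replace each by a hull $Y_v$ and reattach the long arcs. Call the result $X$. Then $\pi_1X$ is free and maps onto $H$. Each $Y_v$ has at most $c\ell$ edges, where $c=3NC/\eta$. A path in $Y_v$ between images of vertices of $\Delta_v$ represents the same element of $\Gamma$ as some path in $\Delta_v$ between those vertices.

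\medskip\noindent{\bf The local estimate.} {\em Taut paths $\alpha$ in $X$ of length at most $A\ell$ satisfy $|\alpha|\le\lambda(\|\alpha\|+\ell)$, where $\lambda$ depends on $C,N,\eta$ but not on $A$ or $K$.}

If $\alpha$ is a segment of a long arc, use (\ref{Move}). Otherwise $\alpha=u_1\alpha_0u_2$, where $\alpha_0$ is taut in some $Y_v$ and the $u_i$ are possibly empty end segments of long arcs. By Lemma \ref{Hull}(3),
$$|\alpha_0|\le\lambda_0(\|\alpha\|+|u_1|+|u_2|).$$
So it suffices to bound $|u_1|$ and $|u_2|$.

If they share no edge, (\ref{Move}) gives $|u_i|\le\|\alpha\|+c\ell$. The term $c\ell$ allows us, when the other segment is empty, to extend $\alpha$ to the image of a vertex of $\Delta_v$.

If they share an edge, they lie at the same end of the same arc. Reversing $\alpha$ if necessary, we have $\alpha=u'u\alpha_0u^{-1}$, where $\alpha_0$ is an essential loop. By (\ref{Move}), $|u'|\le\|\alpha\|$. So a geodesic word $\gamma$ for $u\alpha_0u^{-1}$ has length at most $2\|\alpha\|$.

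Take a reduced diagram for this equality with at most $2A/\eta$ faces. Wedge it to $Y_v$ at the start of $\alpha_0$ and fold, obtaining an expansion $Y$. The two copies of $u$ are identified. Thus $\gamma$ becomes a loop at the start of $u$, freely homotopic to $\alpha_0$, which is essential in $Y$ by Lemma \ref{Hull}(2).

Let $Z\subset Y$ minimize $\Phi$ among the subcomplexes containing $Y_v\cup\gamma$. Then $Z$ is strong, and
$$\eta E(Z)\le\Phi(Z)\le3NC\ell+2\|\alpha\|.$$
Distinct factors of a free product contain no conjugate nontrivial elements. So $\gamma$ and $\alpha_0$ lie in the same component of $Z$, and a path $w$ of length at most $E(Z)$ joins the ends of $u$ in $Z$. As $Y$ is an expansion of $\Delta_v$, we have $w=up$ in $\Gamma$ for some loop $p$ in $\Delta_v$. Now (\ref{Move}) gives $|u|\le E(Z)$, which proves the estimate.

\medskip
Define $A(C)$ to be at least $C$, at least the constant of Fact \ref{Quasi} for this $\lambda$, and at least $2\lambda'$. Then every taut path in $X$ satisfies
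\begin{equation}\label{Global}
|\alpha|\le\lambda'(\|\alpha\|+\ell).
\end{equation}
In particular, a taut loop at the base vertex with $\|\alpha\|\le1$ has length at most $A\ell$. It crosses no long arc, so it lies in the hull $Y_o$ containing the base vertex.

\medskip\noindent{\bf Freeness.} If such a loop is trivial in $\Gamma$, it has length zero by Lemma \ref{Hull}(3). Hence $H\cong\pi_1X$ is free.

\medskip\noindent{\bf The generators.} Suppose $a_1,\ldots,a_j\in H$. They are represented by loops of length at most $A\ell$ in $Y_o$. Wedge diagrams for these $j$ equalities to $Y_o$ at the base vertex, and fold. For $K$ large the result is an expansion $Y$. It contains one-edge loops labelled $a_1,\ldots,a_j$ at the base vertex. These edges are special, so $Y$ collapses onto a graph containing them. Hence they are part of a basis of $\pi_1Y\cong\pi_1Y_o$, which is a free factor of $H$. Taking $j=N+1$ shows that $H\neq\Gamma$.

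\medskip\noindent{\bf The chain condition.} Suppose there is a strictly ascending chain $H_1<H_2<\cdots$ of $N$-generated subgroups, and choose one whose largest rank is minimal. If each term lay in a proper free factor of a later term, those factors would give a chain of smaller rank. So, after discarding initial terms, every $H_j$ is algebraic over $H_1$.

Construct $\Delta^j$ and $X^j$ for $H_j$ as above. By (\ref{Global}), the taut loops in $X^j$ representing a fixed generating set of $H_1$ have lengths bounded independently of $j$. They cross every long arc. Otherwise $H_1$ would lie in the free factor carried by the base component of the complement of that arc. That factor would then be all of $H_j$, contrary to the minimality of $\Delta^j$. Thus the graphs $\Delta^j$ have bounded size, and there are only finitely many $H_j$, a contradiction.
\end{proof}

\section{Main Theorem}

\begin{proof}[Proof of Theorem \ref{Main}]
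Take $k$ and $N\ge q$ from Corollary \ref{Types}, then $K>N$ from Proposition \ref{RandomTame}, and then $n_0\ge K$ from Lemma \ref{Count}. For $n\ge n_0$, with probability at least $1-n^{-\eta\ell}$, both $\Gamma$ and $\F_n$ are $N$-tame.

In both groups, the tuple $\bar a=(a_1,\ldots,a_q)$ is part of a basis of every $N$-generated subgroup containing it. So in both groups $\cl_k\langle\bar a\rangle=\langle\bar a\rangle$ is free on $\bar a$. The two copies of $\bar a$ are therefore related by $\sim_k$, and Corollary \ref{Types} completes the proof.
\end{proof}

Some lower bound on the number of generators is necessary.

\begin{proposition}\label{Sharp}
Let $0<d<1/2$ and $2\le n\le q$. With probability tending to $1$ as $\ell\to\infty$, some universal sentence with at most $q$ quantifiers is true in all free groups and false in $\Gamma$.
\end{proposition}
\begin{proof}
Given all letters of a relator but the last, its possible exponent-sum vectors affinely span $\mathbb Q^n$. So the vector of a random relator avoids any given proper subspace with probability at least $1/(2n-1)$. The number of relators tends to infinity, so with probability tending to $1$ the abelianization of $\Gamma$ is finite. Then every homomorphism from $\Gamma$ to a free group is trivial, and free groups satisfy
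$$\forall x_1\ldots\forall x_n\Bigl(\bigwedge_{r\in R}r(\bar x)=1\ \rightarrow\ \bigwedge_{i\le n}x_i=1\Bigr).$$
This sentence fails in $\Gamma$, which is infinite with probability tending to $1$ by Gromov's theorem \cite{Oll05}.
\end{proof}

Our last statement uses two further results. All nonabelian free groups of finite rank satisfy the same sentences \cite{KM,Se6}. Also, for fixed $n\ge2$ and $d<1/2$, any given sentence has the same truth value in $\Gamma$ as in a nonabelian free group, with probability tending to $1$ as $\ell\to\infty$ \cite[Theorem 2]{KMS}. The second result is needed only for bounded $n$ in part (1).

\begin{corollary}\label{Uniform}
Let $0<d<1/2$. Let $\Gamma_i$ be a random group on $n_i\ge2$ generators, of density $d$ at length $\ell_i\ge3$, where $n_i+\ell_i\to\infty$.
\begin{enumerate}
\item A sentence is true in $\Gamma_i$ with probability tending to $1$ if and only if it is true in a nonabelian free group.
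\item The following are equivalent:
\begin{enumerate}
\item for every $q$, with probability tending to $1$, the group $\Gamma_i$ agrees with a nonabelian free group on all sentences of quantifier rank at most $q$;
\item $n_i\to\infty$.
\end{enumerate}
\end{enumerate}
\end{corollary}
\begin{proof}
Every subsequence has a further subsequence along which either $n_i\to\infty$, or $n_i$ is constant and $\ell_i\to\infty$. In the first case Theorem \ref{Main} gives (1) and (2a). In the second case \cite{KMS} gives (1), and Proposition \ref{Sharp} shows that (2a) fails.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AO} G. Arzhantseva, A. Ol'shanskii, The class of groups all of whose subgroups with lesser number of generators are free is generic, Math. Notes 59 (1996).
\bibitem{BF} M. Bestvina, M. Feighn, Counting maps from a surface to a graph, Geom. Funct. Anal. 15 (2005).
\bibitem{CDP} M. Coornaert, T. Delzant, A. Papadopoulos, G\'eom\'etrie et th\'eorie des groupes, Lecture Notes in Math. 1441, Springer, 1990.
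\bibitem{Hru} E. Hrushovski, A new strongly minimal set, Ann. Pure Appl. Logic 62 (1993).
\bibitem{KMy} I. Kapovich, A. Myasnikov, Stallings foldings and subgroups of free groups, J. Algebra 248 (2002).
\bibitem{KS} I. Kapovich, P. Schupp, On group-theoretic models of randomness and genericity, Groups Geom. Dyn. 2 (2008).
\bibitem{KW} I. Kapovich, R. Weidmann, Freely indecomposable groups acting on hyperbolic spaces, Internat. J. Algebra Comput. 14 (2004).
\bibitem{KMS} O. Kharlampovich, A. Miasnikov, R. Sklinos, First-order sentences in random groups III, arXiv:2507.19740.
\bibitem{KM} O. Kharlampovich, A. Myasnikov, Elementary theory of free non-abelian groups, J. Algebra 302 (2006).
\bibitem{KhS1} O. Kharlampovich, R. Sklinos, First-order sentences in random groups I: universal sentences, arXiv:2106.05461.
\bibitem{KhS2} O. Kharlampovich, R. Sklinos, First-order sentences in random groups II: $\forall\exists$-sentences, arXiv:2212.11780.
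\bibitem{Lot} M. Lothaire, Combinatorics on Words, Cambridge University Press, 1997.
\bibitem{LW} L. Louder, H. Wilton, Negative immersions for one-relator groups, Duke Math. J. 171 (2022).
\bibitem{Ma1} S. Massalha, Sentences over random groups I: existential sentences, arXiv:2406.15080.
\bibitem{Ma2} S. Massalha, Sentences over random groups II: sentences of minimal rank, arXiv:2406.15089.
\bibitem{MW} J. McCammond, D. Wise, Coherence, local quasiconvexity, and the perimeter of 2-complexes, Geom. Funct. Anal. 15 (2005).
\bibitem{Mer} Yu. Merzlyakov, Positive formulae on free groups, Algebra i Logika 5 (1966).
\bibitem{MVW} A. Miasnikov, E. Ventura, P. Weil, Algebraic extensions in free groups, arXiv:math/0610880.
\bibitem{Oll04} Y. Ollivier, Sharp phase transition theorems for hyperbolicity of random groups, Geom. Funct. Anal. 14 (2004).
\bibitem{Oll05} Y. Ollivier, A January 2005 invitation to random groups, Ensaios Matem\'aticos 10, 2005.
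\bibitem{Se3} Z. Sela, Diophantine geometry over groups III: rigid and solid solutions, Israel J. Math. 147 (2005).
\bibitem{Se6} Z. Sela, Diophantine geometry over groups VI: the elementary theory of a free group, Geom. Funct. Anal. 16 (2006).
\bibitem{Tsai} T.-H. Tsai, Freiheitssatz and phase transition for the density model of random groups, arXiv:2111.08958.
\end{thebibliography}

\end{document}
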